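\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathabx}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\spinc}{\mathrm{spin}^c}
\newcommand{\HFhat}{\widehat{\mathit{HF}}}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\HSf}{\widehat{\mathit{HS}}}
\newcommand{\HSt}{\widecheck{\mathit{HS}}}
\newcommand{\HSb}{\overline{\mathit{HS}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fk}{\mathfrak{k}}
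\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cone}{\operatorname{Cone}}
\DeclareMathOperator*{\holim}{holim}

\title[Heegaard diagrams and Pin(2)-monopole Floer homology]{Heegaard diagrams and the Pin(2)-monopole Floer homology of rational homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use nice Heegaard diagrams to compute the $\Pin$-monopole Floer homology of an arbitrary spin rational homology sphere, as a graded $\BF[Q]/(Q^3)$-module. In particular, these groups and their correction terms $\alpha,\beta,\gamma$ are algorithmically computable. The proof rests on Bloom's link surgery complex, Lekili's description of sutured Floer homology by closures, and a rigidity property of multi-filtered Heegaard Floer complexes.
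\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Seiberg--Witten equations on a spin $3$-manifold have a $\Pin$ symmetry. Manolescu built this symmetry into a Floer homology and extracted three correction terms, whose properties disprove the Triangulation Conjecture \cite{Ma}. Lin then gave a Morse--Bott construction in the framework of Kronheimer and Mrowka \cite{L1}. It produces modules $\HSt$, $\HSf$, $\HSb$ over $\BF[[V]][Q]/(Q^3)$, where $\BF=\BF_2$, together with correction terms $\alpha,\beta,\gamma$. We work with Lin's version. The $\Pin$ theories have been computed for Seifert spaces \cite{St}, for certain plumbings \cite{Dai}, and for some surgeries and connected sums \cite{L4,L2}. To our knowledge, no method has been available for a general homology sphere.

Monopole Floer homology is isomorphic to Heegaard Floer homology \cite{KLT,CGH,Ta}, which is much more accessible to computation. Those isomorphisms were not designed to keep track of the symmetry, however. The involutive Heegaard Floer homology of Hendricks and Manolescu \cite{HM} models its first-order part, corresponding to the subgroup $\Z/4\subset\Pin$. At that order the analogy is close. For example, Lin constructed a spectral sequence from Bar-Natan homology to the involutive monopole Floer homology of the branched double cover \cite{L3}, and Alishahi, Truong, and Zhang constructed its Heegaard Floer counterpart \cite{ATZ}. The goal behind the involutive theory is to obtain the $\Pin$ theory itself from Heegaard diagrams. This requires homotopies of every order, and a comparison of those homotopies with gauge theory.

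Our main theorem does this for rational homology spheres. In Definition \ref{def:C} we introduce, for each $N\geq1$, a finite-dimensional chain complex $\C_N(Y,\s)$ with a free involution $\jmath$. It is assembled from the hat complexes of finitely many nice Heegaard diagrams, and the maps between these complexes are found by linear algebra. Let $\C_N^\jmath$ be the invariant subcomplex. Let $Q$ act on its homology by the connecting map of
\[
0\to \C_N^\jmath\to \C_N\xrightarrow{1+\jmath}\C_N^\jmath\to0 .
\]

\begin{theorem}\label{thm:main}
Let $Y$ be a rational homology sphere with a self-conjugate $\spinc$ structure $\s$, and let $h$ be the highest degree in which $\HFhat(Y,\s)$ is nonzero. There are isomorphisms
\[
H_d\big(\C_N^\jmath(Y,\s)\big)\cong\HSf_{d-1}(Y,\s)\qquad\text{for all } d\geq h+2-N,
\]
and they commute with $Q$ in this range.
\end{theorem}

\begin{theorem}\label{thm:alg}
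There is an algorithm which, given a triangulated rational homology sphere with a self-conjugate $\spinc$ structure, computes $\alpha$, $\beta$, and $\gamma$. It also computes the groups $\HSt$, $\HSf$, and $\HSb$, with the action of $Q$, in any prescribed finite range of degrees.
\end{theorem}

We do not identify the action of $V$, and we do not treat manifolds with $b_1>0$.

The idea is as follows. A surface bundle $Z$ over the circle, with its two extremal $\spinc$ structures, behaves like a free $\Pin$ orbit. Connected sums of $Y$ with copies of $Z$ therefore resolve the Floer complex of $Y$, in the manner of Milnor's join construction. Each term of this resolution is a sutured Floer complex. We equip it with so many filtrations that it has no filtered endomorphisms of positive degree. All the higher homotopies in the resolution are then forced.

Our main tools are Bloom's link surgery complex \cite{Bl} and the nice diagrams of Sarkar and Wang \cite{SW}. The isomorphisms of \cite{KLT,Le} are used only to count dimensions and to fix gradings. Separating Heegaard generators by drilling out arcs is an idea of Baldwin, Li, and Ye \cite{BLY}. The twisted sutures and bypass maps that we use on the drilled arcs come from Etnyre, Vela-Vick, and Zarev \cite{EVZ} and from Li and Ye \cite{LY}. Determining conjugation by rigidity, rather than by Heegaard moves, goes back to Hendricks and Lipshitz \cite{HL}.

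\subsection{Organization}
In \S2 we set up the filtered Heegaard Floer complexes and collect what we need from monopole Floer homology. In \S3 we realize these filtered complexes by monopole surgery maps. In \S4 we construct $\C_N$ and prove Theorem \ref{thm:main}. In \S5 we give an example and prove Theorem \ref{thm:alg}.

\section{Background}

All coefficients are in $\BF$. Throughout, $Y$, $\s$, and $h$ are as in Theorem \ref{thm:main}.

\subsection{Filtered complexes}\label{sec:filt}
Let $T$ be a finite set. A \emph{$T$-filtered complex} is a complex with a finite decomposition $C=\bigoplus_{\ba\in\Z^T}C_\ba$ whose differential does not increase any coordinate of $\ba$. We write $\Gr_\ba C$ for its graded pieces. By cancellation, $C$ admits a filtered deformation retraction onto a \emph{minimal model}, with underlying space $\bigoplus_\ba H_*(\Gr_\ba C)$.

A diagram $X$ of complexes indexed by the grid $\{0,\dots,m\}^T$ gives a $T$-filtered complex, namely its homotopy colimit, in which a chain $\ba_0<\dots<\ba_k$ has level $\ba_k$. The total homology is that of $X(m,\dots,m)$. The piece $\Gr_\ba X$ is equivalent to the iterated cone of the maps $X(\ba-e_t)\to X(\ba)$, over those $t$ with $a_t>0$. Forgetting the filtration $t$ corresponds to restricting to the face $a_t=m$.

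\subsection{Heegaard diagrams and tours}
Fix disjoint balls $B_j=\Delta_j\times[-1,1]$ in $Y$, for $1\le j\le N$. A \emph{signed set} is a subset $S\subset\{\pm1,\dots,\pm N\}$ disjoint from $-S$. For $S\neq\emptyset$, let $Y(S)$ be the complement of the balls $B_{|j|}$ with $j\in S$. Its sutures are the equators, oriented according to the signs.

Consider properly embedded arcs in $Y(S)$ that run from $R_-$ to $R_+$ and miss the remaining balls. A \emph{tour} is a cyclic sequence of such arcs, each beginning on the sphere where the previous one ends. A \emph{system} $T$ is a finite set of tours, all of whose arcs are disjoint.

A \emph{diagram} for $T$ is a sutured Heegaard diagram for the exterior of these arcs, with one meridional suture for each arc. We collapse its boundary circles to basepoints $w_j$, one for each $j\in S$, and \emph{markers} $z$, one for each arc. Forgetting the markers leaves a multi-pointed diagram for $Y$. Generators always represent $\s$, and domains always avoid the $w_j$.

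Let $\Sigma_j^\alpha$ and $\Sigma_j^\beta$ be the components of $\Sigma\setminus\boldsymbol\alpha$ and $\Sigma\setminus\boldsymbol\beta$ that contain $w_j$. The \emph{region graph} has vertex set $S$. It has an edge from $i$ to $j$ for each region in $\Sigma_i^\alpha\cap\Sigma_j^\beta$ without a basepoint. A marker in that region represents an arc from sphere $i$ to sphere $j$. The periodic domains are the sums $\sum c_j(\Sigma^\alpha_j-\Sigma^\beta_j)$. They have index zero, and multiplicity $c_i-c_j$ on an edge from $i$ to $j$. Hence a diagram is admissible exactly when its region graph is strongly connected.

For a tour $t$ and a domain $D$ from $x$ to $y$, the formula
\[
A_t(x)-A_t(y)=\sum_{z\in t}n_z(D)
\]
is thus independent of $D$. The gradings $A=(A_t)_{t\in T}$ make the hat complex of an admissible diagram into a $T$-filtered complex $\F(S,T)$. Heegaard moves that avoid the markers induce filtered homotopy equivalences. By adding basepoints next to an existing one, we obtain for $S\subset S'$ a filtered equivalence
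\begin{equation}\label{eq:stab}
\F(S',T)\simeq\F(S,T)\otimes\Lambda^{\otimes|S'\setminus S|},\qquad \Lambda=\BF_{(0)}\oplus\BF_{(-1)}.
\end{equation}
We normalize the Maslov grading $\gr$ so that $H_*(\F(S,T))$ has top degree $h$. We normalize $A_t$ so that the highest nonacyclic graded piece for $A_t$ alone is at level $0$. Then \eqref{eq:stab} respects all normalizations.

A \emph{polygon} is an empty embedded bigon or rectangle. In any diagram a polygon contributes $1$ to the differential. In a nice diagram, the nonnegative domains of index one are exactly the polygons \cite{SW}, \cite[\S6]{OSS}. We call an embedded bigon or rectangle \emph{removable} if the regions outside it form a strongly connected graph on $S$. A diagram for $T$ is \emph{full} if every simple directed cycle of the region graph, including every loop, is traced by the markers of some tour. It is \emph{good} if it is nice and full, has at least two $\alpha$-curves, and all its polygons are removable.

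\begin{lemma}\label{lem:domains}
Consider a full diagram for $T$.
\begin{enumerate}
\item[(a)] We have $A(y)\le A(x)$ if and only if there is a nonnegative domain from $x$ to $y$. If the diagram is admissible, then $A$ is injective on generators.
\item[(b)] Let $D$ be removable, and let $T_D$ consist of the tours with no marker in $D$. Any two generators with the same $T_D$-grading are joined by a domain supported in $D$. If $D$ is a polygon from $x$ to $y$, then $x$ and $y$ span an acyclic graded piece of $\F(S,T_D)$.
\item[(c)] A nice diagram is admissible. If $x\ne y$ and $A(y)\le A(x)$ in such a diagram, then $\gr(x)-\gr(y)\geq1$, with equality exactly when there is a polygon from $x$ to $y$. In a good diagram that polygon is unique.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Integer weights on a directed graph with no negative cycle can be made nonnegative by adding $c_i-c_j$, for suitable integers $c_j$. This gives the first claim. If $A(x)=A(y)$, there are nonnegative domains in both directions, and their sum is periodic. In an admissible diagram both vanish.

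(b) On a strongly connected graph, weights that sum to zero on all directed cycles have the form $c_i-c_j$. This gives the first claim. Now let $D'$ be a domain that starts at $x$ and is supported in the polygon $D$. No attaching curve lies entirely in the disk $D$. So on each curve, $\partial D'$ is zero or is an arc in $D$ with an endpoint at a coordinate of $x$. Since $D$ is empty, $\partial D'$ is supported in $\partial D$. Therefore $D'=0$ or $D'=D$.

(c) For a nonzero nonnegative domain, the index $e(D)+n_x(D)+n_y(D)$ is positive, because $e(D)\geq0$ and $\partial D$ passes through a coordinate of $x$. This gives admissibility and, with (a), the inequality. Two polygons from $x$ to $y$ differ by a periodic domain that is nonnegative outside one of them. If that polygon is removable, the periodic domain is zero.
\end{proof}

\begin{lemma}\label{lem:good}
Every system is contained in a system that has a good diagram.
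\end{lemma}

\begin{proof}
Start from a handle decomposition of the exterior with at least two $1$-handles, in which any two components of $R_-$ are joined by at least three $1$-handles. Apply the Sarkar--Wang algorithm \cite[\S4]{SW}, \cite[\S6]{J1} to the multi-pointed diagram. Its finger moves and handleslides take place near graphs, which we choose to miss the markers. It changes the $\alpha$-curves only by isotopy. Then add tours to make the diagram full.

Suppose that a polygon $D$ is not removable. There is then a proper nonempty subset $J\subset S$ such that $D$ contains every edge leaving $J$. Put $P=\sum_{j\in J}(\Sigma_j^\alpha-\Sigma_j^\beta)$. The domain $D-P$ is nonnegative of index one, so it is a polygon with the same corners as $D$. Thus $\partial P$ involves at most two $\alpha$-curves. By our choice of handles it involves at least three, a contradiction.
\end{proof}

\subsection{Monopole Floer homology}
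We write $\hat C$ for the ``from'' complex of \cite{KM1}, and $\HM$ for its homology. We raise its grading by one. The absolutely graded isomorphism with $\mathit{HF}^-$ \cite{CGH,Ta,HR,Ra,CG} then shows that $\HM(Y,\s)$ has top degree $h$. In a non-torsion $\spinc$ structure, $\HM$ is finite-dimensional and agrees with the ``to'' version.

\subsubsection{Diagrams of cobordisms}\label{sec:diagrams}
We will use finite posets of $\spinc$ $3$-manifolds, related by cobordisms that are supported in disjoint regions. The $\spinc$ structure on a composite will always be determined by its restrictions to the pieces. Stretching along the intermediate manifolds of a chain gives a cube of metrics. Counting monopoles over these cubes gives a homotopy coherent diagram of complexes, as in \cite{Bl}. When convenient, we make such a diagram strict by the bar construction.

\subsubsection{Surgery}\label{sec:surgery}
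Let $Z_n$ denote $n$-surgery on a framed knot in a closed manifold $Z$. The $2$-handle cobordisms
\[
Z\to Z_n\to Z_{n+1}\to Z
\]
induce an exact triangle \cite{KMOS}. For a link, Bloom \cite{Bl} identifies the iterated cone of the maps $Z_{n+1}\to Z$, one for each component, with the complex of the manifold obtained by doing all the surgeries $Z_n$. This identification commutes with the cobordism maps for any further components. Both statements split according to the restriction of the $\spinc$ structure to the link complement.

The composite $Z_n\to Z_{n+1}\to Z$ is a blow-up of the $2$-handle cobordism $Z_n\to Z$. Likewise $Z\to Z_n\to Z_{n+1}$ is a blow-up of $Z\to Z_{n+1}$. A $\spinc$ structure has two extensions to the blow-up with $c_1=\pm1$ on the exceptional sphere, and both induce the original map \cite[\S39.3]{KM1}. Their restrictions to the middle manifold differ by the meridian of the knot.

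\subsubsection{Connected sums}\label{sec:sums}
Let $Z$ be a surface bundle over the circle with fiber of genus at least two, and let $\fk$ be the $\spinc$ structure of the fiberwise tangent planes. Then $\HM(Z,\fk)=\BF$. It is generated by the relative invariant of a Lefschetz fibration over the disk \cite[\S3]{Si}. Removing a ball from this filling gives a $\spinc$ cobordism $S^3\to Z$, and hence cobordisms $e\colon Y'\to Y'\#Z$.

The connected sum theorem of Bloom, Mrowka, and Ozsv\'ath \cite[Theorem 5]{L2} (see also \cite[V, \S6]{KLT}) gives a quasi-isomorphism
\[
\cone(U\otimes1+1\otimes U)\to\hat C(Y'\#Z),
\]
where the cone is formed on $\hat C(Y')\otimes\hat C(Z)$. It is defined by counting monopoles on the $1$-handle cobordism from $Y'\sqcup Z$, first with no constraint and then with a point constraint moving from one leg to the other. The pair $(\hat C(Z,\fk),U)$ is equivalent to $(\BF,0)$, so
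\begin{equation}\label{eq:sum}
e\colon \hat C(Y')\to\hat C(Y'\#Z)\quad\text{is equivalent to the inclusion}\quad\hat C(Y')\to\cone(U).
\end{equation}
The same holds when $\hat C(Y')$ is replaced by the total complex of a cube of cobordisms supported away from the connected sum. Indeed, the same counts over the families of \S\ref{sec:diagrams} define a map of cubes, and it is a quasi-isomorphism at every vertex.

\subsubsection{Closures}
Let $(M,\gamma)$ be a connected sutured manifold with $k$ boundary components, each of them balanced. Close up each boundary component separately, as in \cite{KM2}, using a connected auxiliary surface. We assume that each auxiliary surface contains a subsurface of genus $2k$ on which the gluing is the identity. The result is a closed manifold $Z$ with distinguished surfaces $R_1,\dots,R_k$. Extending vector fields vertically gives a map $\cl$ from relative $\spinc$ structures on $M$ to $\spinc$ structures on $Z$ \cite[\S6.2]{KM2}.

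\begin{lemma}\label{lem:closure}
If $\langle c_1(\ft),[R_j]\rangle=\chi(R_j)$ for every $j$, then
\[
\dim\HM(Z,\ft)=\sum_{\cl(\fr)=\ft}\dim\SFH(M,\gamma,\fr).
\]
\end{lemma}

\begin{proof}
First suppose that a single connected auxiliary surface is used for all of $\partial M$. For each extremal $\ft$, Lekili \cite[Corollary 4 and \S3]{Le} computes $\mathit{HF}^+(Z,\ft)$ from a sutured Floer complex of $M$. A generator belongs to $\ft$ when its modified gradient field, extended vertically, represents $\ft$. The formula then follows from \cite{KLT}.

One passes from our closure to such a closure by excisions along vertical tori, lying over nonseparating curves in the fixed subsurfaces. Excision gives isomorphisms with local coefficients along the dual curves \cite[\S3]{KM2}; see \cite[\S2]{Si} for characteristic two. These local coefficients do not change the total extremal rank \cite[Lemma 4.9]{KM2}. They cannot increase the rank in any $\spinc$ structure, so they change none of these ranks. The excision cobordism is a product away from the tori, so it preserves the restriction of $\ft$ to their complement. Finally, this restriction determines $\ft$ among the extremal structures whose $c_1$ vanishes on the vertical tori over the dual curves. All closures $\cl(\fr)$ have this property, and by adjunction so do all extremal structures with nonzero homology.
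\end{proof}

\subsubsection{The $\Pin$ theory}\label{sec:pin}
For an equivariant Morse--Bott perturbation, conjugation defines a chain involution $\jmath$ of $\hat C(Y,\s)$. The group $\HSf(Y,\s)$ is the homology of the invariant subcomplex \cite{L1}. The inclusion $(1+\jmath)\hat C\subset\hat C^\jmath$ is a quasi-isomorphism. This gives the Gysin sequence relating $\HSf$ and $\HM$, whose connecting map is $Q$. Maps for families of metrics are defined in this setting on the quasi-isomorphic subcomplex of chains transverse to the moduli spaces \cite[\S3]{L2}.

\section{Computation of surgery complexes}

Fix a finite collection of disjoint tours, together with their reverses, and a large integer $m$. In \S\ref{sec:construction} we construct closed $\spinc$ manifolds $(Y_S,\s_S)$. For each system $T$ in $Y(S)$ drawn from the collection, and each element $\fu$ of a $(\Z/m)^T$-torsor $\U_T$, we construct a diagram $X(S,T)$ of monopole Floer complexes on the grid $\{0,\dots,m\}^T$. It is graded modulo $2g-2$ for some $g\geq m$, and $X(S,\emptyset)=\hat C(Y_S,\s_S)$. We say that a statement holds \emph{for most $\fu$} if the proportion of exceptions is $O(1/m)$.

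\begin{proposition}\label{prop:surgery}
\leavevmode
\begin{enumerate}
\item[(a)] Let $T\subset T^+$ be systems in $Y(S)$. For most $\fu$, the $2$-handle map $X(S,T^+)\to X(S,T)$ is a $T$-filtered homotopy equivalence.
\item[(b)] Let $T$ have a good diagram. One can add finitely many tours to the collection, independently of $m$, so that the following holds. For most $\fu$, there is a grading-preserving filtered homotopy equivalence $X(S,T)\simeq\F(S,T)$, up to a translation of the filtration.
\end{enumerate}
\end{proposition}

\subsection{The surgery link}\label{sec:construction}
A tour and its reverse will share all the geometric data below.

Slide the endpoints so that, at each junction of each tour, the two endpoints are adjacent points of the equator. Attach a product $1$-handle at these two points. The arcs of a tour $t$ and the cores of its handles form a knot $K_t$, with meridian $\mu_t$. Fix a framing of $K_t$, and call one of its handles the \emph{main handle} $h_t$.

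Let $M$ be $Y(S)$ with all the handles attached except the main ones. In $M$, each tour becomes a single arc with both ends on one boundary component. Let $M_T$ be the exterior of the arcs of $T$ in $M$, with meridional sutures, after their initial and final points have been pushed into $R_-$ and $R_+$ respectively.

Integral surgery on $K_t\subset M\cup h_t$ also produces the exterior of $t$. The tube around $t$ is now the side of $h_t$, and the suture runs along it twice. Changing the surgery coefficient by one has the same effect as twisting the suture once around the tube. We refer to the resulting twisting parameter as the \emph{level}.

On the side of $h_t$, choose $m$ consecutive annuli, called \emph{sites}. In such an annulus there is a bypass triple of the following form. Two of its patterns, called $\mathsf 0$ and $\mathsf 1$, have two through-strands and differ by a Dehn twist. The third, $\mathsf c$, has a core circle and two boundary-parallel arcs, and it turns the exterior of $t$ into $M_{\{t\}}$.

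A bypass triple is a surgery triad \cite{Oz,BS}. To see this, attach a product handle at the ends of the bypass arc, and let the \emph{site knot} be the union of the pushed-in arc and the core. Surgery on this knot drills out a boundary-parallel arc. For two consecutive coefficients the disk of parallelism is a product disk, and cutting along it gives the other two patterns. We name the patterns so that the cobordisms run $\mathsf1\to\mathsf c\to\mathsf0\to\mathsf1$, and we arrange that $\mathsf 1$ is the pattern present before surgery.

All these handles are thickenings of bands attached to the disks $\Delta_j$. For each junction band, let $d$ be the loop through it. Attach one more band to obtain a loop $b$ meeting $d$ once. In the resulting punctured torus, let $\ell$ be a simple closed curve in the class $d+mb$. Now cap off the whole boundary with one connected surface of genus at least $2N$. We do this so that the closed surfaces $R_j$ all have the same genus $g\geq m$. Let $Z_j$ be the mapping torus of the product of the Dehn twists along the disjoint curves $\ell\subset R_j$. Taking connected sums at the balls $B_{|j|}$, put
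\[
Y_S=Y\mathbin{\#}\Big(\mathop{\#}_{j\in S}Z_{|j|}\Big).
\]
Let $\s_S$ be the sum of $\s$ with $\fk$ or its conjugate on each $Z_{|j|}$, according to the sign of $j$. Then $Y_S$ is a closure of $M$, and the surgeries above yield closures of the corresponding sutured manifolds.

The group $H_2(Z_j)$ is generated by $R_j$ and the vertical tori over curves disjoint from all the $\ell$. Also, $d=-mb$ in $H_1(Z_j)$. We obtain three facts.
\begin{enumerate}
\item[(H1)] The class $c_1(\s_S)$ takes values in $(2g-2)\Z$.
\item[(H2)] The group $H_1(M)$ injects into $H_1(Y_S)$. The knots $K_t$ and the site knots are rationally independent in the quotient.
\item[(H3)] In the first homology of the complement of these knots, the $\mu_t$ with $t\in T$ generate a subgroup $(\Z/m)^T$. Each site knot meets a vertical torus once, and that torus misses all the other knots.
\end{enumerate}

For $\ba\in\{0,\dots,m\}^T$, do $m$-surgery on $K_t$ for each $t\in T$, and put the pattern $\mathsf1^{a_t}\mathsf0^{m-a_t}$ on its sites. Consider the $2$-handle cobordism from the result back to $Y_S$. By (H2), it has the same second homology as $Y_S$. By (H3), the extensions of $\s_S$ over it form a $(\Z/m)^T$-torsor $\U_T=\prod_t\U_t$, which is independent of $\ba$ and is unchanged when $S$ is enlarged. Also by (H3), every class in $H^1$ of an intermediate manifold extends over the later handles. So $\spinc$ structures glue uniquely.

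Thus $\fu\in\U_T$ defines a diagram $X(S,T)$ as in \S\ref{sec:diagrams}. The handles that undo the surgeries on $K_t$, for $t\in T^+\setminus T$, give the map in Proposition \ref{prop:surgery}(a). By (H1), we can grade all these complexes modulo $2g-2$, so that the $2$-handle cobordisms and the cobordisms $e$ from $Y$ have degree zero.

The \emph{class} of a $\spinc$ structure is its restriction to the complement of the site knots. By (H2) and (H3), distinct elements of $\U_T$ have distinct classes. At a grid point, every other structure in the class of $\fu$ violates the adjunction inequality on one of the tori in (H3). The other structures therefore contribute an acyclic subcomplex to Bloom's cube. Consequently $H_*(\Gr_\ba X(S,T))$ is the Floer homology, in the class of $\fu$, of the manifold with patterns
\begin{equation}\label{eq:cell}
\mathsf1^{a_t-1}\,\mathsf c\,\mathsf0^{m-a_t}\quad(a_t>0),\qquad\qquad\mathsf0^m\quad(a_t=0).
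\end{equation}
When all $a_t$ are positive, this manifold is a closure of $M_T$.

\subsection{Computing the graded pieces}

\begin{lemma}\label{lem:cells}
There are signs $\kappa=(\kappa_t)$ with the following property. For most $\fu$, there is a vector $\bv(\fu)\in\Z^T$ such that
\[
\dim H_*(\Gr_{\bv(\fu)+\kappa\bb}X(S,T))=\dim H_*(\Gr_\bb\F(S,T))\qquad\text{for all }\bb\in\Z^T.
\]
The vectors $\bv(\fu)$ are compatible with passing to subsystems. The sign $\kappa_t$ depends only on the local model for the sites of $t$.
\end{lemma}

There are two local models, the chosen one and the one seen by the reversed tour.

\begin{proof}
Decompose $M_T$ along the punctured cocores of the handles traversed by the tours, co-oriented along the tours. The result is the exterior of the original arcs in $Y(S)$, up to product handles. The outer $\spinc$ structures of this decomposition are those which become the product structure on these handles when the tours are filled in. Regluing identifies the meridians of the arcs within each tour. By Juh\'asz's decomposition theorem \cite{J1}, \cite[Proposition 5.4]{J2}, the structures $\fr$ on $M_T$ lying over $\s$ therefore correspond to the vectors $\bb\in\Z^T$, with
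\[
\SFH(M_T,\fr)\cong H_*(\Gr_\bb\F(S,T)).
\]

Next we compare different patterns. Suppose that two vector fields agree outside a ball containing a bypass. Their closures have the same class, because the site knot generates the first homology of the union of that ball and its handle. Similarly, suppose that a field on the exterior of $t$ and a field on the filled manifold agree outside a neighborhood of $t$. Then their closures agree off $K_t$. That neighborhood is a ball, so the structure on the filled manifold does not depend on any modifications made inside it.

Together with (H2), this shows that the class of $\cl(\fr)$ at position $\ba$ comes from $\U_T$ exactly when $\fr$ lies over $\s$. It also shows that these classes are compatible with forgetting tours. For fixed $\ba$, the class is an affine function of $\bb$ whose linear part is reduction modulo $m$.

The patterns $\mathsf{c0}$ and $\mathsf{1c}$ on two consecutive sites are isotopic. Use the same isotopy at every pair of sites to identify the sutured manifolds \eqref{eq:cell}. Increasing $a_t$ by one then changes the class of $\cl(\fr)$ by an element of the first homology of an annulus. Write this element as $-\kappa_t\mu_t$. The integer $\kappa_t$ depends only on the local model.

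We examine the local model using a trivial arc in $S^3$. With a suitable reference framing, its exterior at level $n$ is a sutured solid torus whose Floer homology has rank one in each of $|n|$ consecutive $\spinc$ structures, and is zero otherwise \cite[\S9]{J2}.

First, $\mathsf 0$ lies one level below $\mathsf 1$. When $K_t$ is not surgered, the pattern $\mathsf c$ makes $R_j$ compressible, so the map $\mathsf0\to\mathsf1$ is an isomorphism. The map from level $1$ to the unsurgered manifold is nonzero, by the exact triangle. If $\mathsf0$ were one level above $\mathsf1$, that map would factor through the zero group at level $0$. So in general the grid point $\ba$ has level $a_t$ along $t$.

In the example, the bottom of the grid is therefore acyclic, and the top has rank one in each of the $m$ classes. There are $m$ further graded pieces, each of total rank one, so they occupy distinct classes. Thus $\kappa_t$ is a unit modulo every $m$, and $\kappa_t=\pm1$.

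Return to the general case. There are $O(m^{|T|-1})$ positions with a zero coordinate. Their sutured manifolds belong to a finite list that is independent of $m$. By Lemma \ref{lem:closure}, they contribute to only $O(m^{|T|-1})$ classes. At the other positions, Lemma \ref{lem:closure} gives the asserted formula with indices read modulo $m$. For most $\fu$, the finitely many relevant $\bb$ land in $\{1,\dots,m\}^T$ without wrapping around.
\end{proof}

We write the remaining arguments for $\kappa_t=1$. The other sign is excluded at the end of \S\ref{sec:identify}.

\subsection{Proof of Proposition \ref{prop:surgery}(a)}
Put $I=T^+\setminus T$ and $k=|I|$. By Lemma \ref{lem:cells}, for most $\fu$ both sides have acyclic $T$-graded pieces outside a fixed finite set of gradings $\bb$. Fix such a $\bb$, with corresponding structure $\fr$ on $M_T$. Also fix $\fu\in\U_T$ satisfying that lemma, with $\bv(\fu)+\bb\in\{1,\dots,m\}^T$. Let $Z$ be the closure \eqref{eq:cell} of $M_T$ at this position. Its homology in the class of $\fu$ is $H=\HM(Z,\cl(\fr))$, of dimension $r=\dim\SFH(M_T,\fr)$.

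For $\bn\in\Z^I$, let $Z_\bn$ be the surgery on the knots $K_t$ with $t\in I$. Let $O_\bn$ be the $(\Z/m)^I$-torsor of structures on $Z_\bn$ cobordant to $\cl(\fr)$. Each $\ft\in O_\bn$ determines a map
\[
f_\ft\colon\HM(Z_\bn,\ft)\to H.
\]
The lifts of $\fu$ to $\U_{T^+}$ correspond to $O_\bm$, where $\bm=(m,\dots,m)$. We must show that, for all but $O(m^{k-1})$ lifts, the homology of $Z_\bm$ in that class maps isomorphically onto $H$.

\emph{Surjectivity.} First consider one knot $K_t$, in a manifold $Z'$ obtained from $Z$ by bounded surgeries on some of the others. Fix an extremal structure on $Z'$. Let $P_n$ be the set of structures on $Z'_n$ to which it has a nonzero cobordism map. This is a subset of a $\Z/m$-torsor. By the blow-up formula, $P_{n+1}$ is identified with a subset of $P_n\cap(P_n+1)$. By Lemma \ref{lem:closure}, $|P_0|$ is bounded independently of $m$. A nonempty proper subset of $\Z/m$ shrinks under this operation, so $P_n$ is empty for some bounded $n$. By exactness, the map from $Z'_{n+1}$ to $Z'$ is then onto in the extremal structures.

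Treating the knots one at a time, we find a bounded vector $\bn^0$ such that the images of the $f_\ft$ with $\ft\in O_{\bn^0}$ span $H$. At most $r$ of them are needed. By the blow-up formula again, the image of $f_\ft$ for $\ft\in O_\bn$ lies in the image of $f_{\ft'}$ for two elements $\ft'\in O_{\bn+e_t}$. These differ by $\mu_t$ and depend equivariantly on $\ft$. Iterating, each of our chosen images lies in the image of $f_{\ft'}$ for all $\ft'$ in a box in $O_\bm$ with sides $m-O(1)$. Hence $f_{\ft'}$ is onto for all but $O(m^{k-1})$ elements of $O_\bm$.

\emph{Injectivity.} Allow the entry $\infty$, meaning no surgery. Let $r(\bn)$ be the total rank of $Z_\bn$ in the structures that agree with $\cl(\fr)$ off the site knots and the $K_t$, $t\in I$. By (H2) and Lemma \ref{lem:closure}, we have $r(\infty,\dots,\infty)=r$, and $r(\bn)$ is bounded on $\{0,\infty\}^I$. The exact triangle gives
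\[
r(\bn+e_t)\le r(\bn)+r(\bn|_{n_t=\infty}).
\]
It follows that $r(\bm)\le rm^k+O(m^{k-1})$. All but $O(m^{k-1})$ of the $m^k$ classes surject onto $H$. So all but $O(m^{k-1})$ of them map isomorphically. \qed

\subsection{Proof of Proposition \ref{prop:surgery}(b)}\label{sec:identify}
We will impose finitely many conditions, each of which holds for most $\fu$.

\emph{Step 1: polygons.} Consider any full admissible diagram for a system $T'$. By Lemmas \ref{lem:domains}(a) and \ref{lem:cells}, a minimal model of $X(S,T')$ has one basis element for each generator $x$, at level $\bv(\fu)+A(x)$. Write $\deg x$ for its degree. Let $D$ be a removable polygon from $x$ to $y$. Apply Lemma \ref{lem:domains}(b), Lemma \ref{lem:cells}, and part (a) to the subsystem $T'_D$. They show that $x$ and $y$ span an acyclic $T'_D$-graded piece of this minimal model. So $y$ appears in the differential of $x$, and $\deg x=\deg y+1$.

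\emph{Step 2: degrees.} We claim that $\delta(x)=\deg x-\gr(x)$ is constant on the generators of the good diagram. The number $\delta(x)$ is defined whenever $x$ is the only generator in its multi-grading, in a diagram for some system. It depends only on the system and the multi-grading. By part (a), it is unchanged when tours are added.

We will join any two generators by finitely many moves that preserve $\delta$; compare the decomposition of domains in \cite{Kr}. The tours met on the way are the ones to be added to the collection. They are embedded in $Y$ one step at a time. Every system in the sequence contains $T$, and consecutive systems are nested.

Add a parallel copy of each tour of $T$, and let $\Sigma^\circ$ be the complement in $\Sigma$ of the basepoints and all these markers. A \emph{state} consists of an ambient isotopy of $\Sigma^\circ$ applied to the $\alpha$-curves, another applied to the $\beta$-curves, and a generator of the resulting diagram. Because the tours were doubled, all these diagrams are admissible, and any embedded bigon or rectangle containing at most one of these markers is removable. We add further tours as needed to make the diagrams full.

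Along a generic path of states, two kinds of events occur. A small bigon $D$ may appear or disappear away from the generator. The tours avoiding $D$ then form a system for the diagrams both before and after the event. They isolate the generator by Lemma \ref{lem:domains}(b), so $\delta$ is preserved. Alternatively, a coordinate of the generator may pass through a tangency. This replaces one corner of a small bigon by the other, and $\delta$ is preserved by Step 1.

Let $n\geq2$ be the number of $\alpha$-curves. Tracing the generator through the two isotopies gives a path from $\mathbb T_\alpha$ to $\mathbb T_\beta$ in the configuration space of $n$ points in $\Sigma^\circ$. By isotopy extension, two states are connected when their paths are homotopic through such paths.

We use two further moves. Given an embedded arc between two coordinates of the generator, isotope the curves near the arc, fixing these coordinates, so that they are opposite corners of a thin empty rectangle along it. Other strands may cross this rectangle. Passing to the other two corners preserves $\delta$ by Step 1, and inserts a half twist along the arc into the path. Either sign of the twist can be obtained, by choosing which sides lie on $\alpha$-curves. In the same way, an empty bigon around one marker inserts a loop around that marker, with either orientation.

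Half twists generate the kernel of the map from the surface braid group to $\pi_1(\operatorname{Sym}^n\Sigma^\circ)=H_1(\Sigma^\circ)$. The quotient of this homology group by the attaching curves and the loops around the markers is $H_1(Y)$. So any two generators representing $\s$ are joined by our moves, which proves the claim.

\emph{Step 3: the differential.} Suppose that $y$ appears in the differential of $x$ in the minimal model of $X(S,T)$. Then $A(y)\le A(x)$, and $\gr(x)-\gr(y)\equiv1$ modulo $2g-2$. For large $m$ this congruence is an equality, so by Lemma \ref{lem:domains}(c) there is a unique polygon from $x$ to $y$. Step 1 gives the converse. Thus the minimal model is $\F(S,T)$, up to a shift of degree. By part (a) and \eqref{eq:sum}, its homology is $\HFhat(Y,\s)\otimes\Lambda^{\otimes(|S|-1)}$, so the shift is zero.

\emph{Step 4: the sign.} Suppose that $\kappa=-1$ for one of the local models. Take $Y=\Sigma(2,3,7)$ and $|S|=1$, and use that model for every tour. The argument above then applies with the arrows and degrees reversed. It shows that $\HFhat(Y)$ is isomorphic to its dual as a relatively graded vector space. This is false, since $\HFhat(Y)$ has ranks two and one in two adjacent degrees. So $\kappa=1$ for both models. \qed

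\section{The $\Pin$ complex}

\subsection{Construction of the complex}
We choose a system $T_S$ and a good diagram for every nonempty signed set $S$, by induction on $|S|$. For one member $S$ of each pair $\pm S$, apply Lemma \ref{lem:good} to the union of the $T_{S_0}$ with $S_0\subsetneq S$, where $T_\emptyset=\emptyset$. Keep the new arcs disjoint from all earlier ones. For $-S$, use the reversed tours and the conjugate diagram $(-\Sigma,\boldsymbol\beta,\boldsymbol\alpha)$.

Write $\F_S=\F(S,T_S)$. Since $\s$ is self-conjugate, the identity on generators is a filtered, grading-preserving isomorphism $\jmath\colon\F_S\to\F_{-S}$.

\begin{definition}\label{def:C}
Let $\C_N(Y,\s)=\bigoplus_{S\neq\emptyset}\F_S$, where $x\in\F_S$ has degree $\gr(x)-|S|+1$. Equip it with any differential $D=\sum_{S\subset S'}D_{S,S'}$ of degree $-1$ that commutes with $\jmath$ and satisfies the following conditions.
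\begin{enumerate}
\item The component $D_{S,S}$ is the count of polygons.
\item Each component $D_{S,S'}\colon\F_S\to\F_{S'}$ is $T_S$-filtered.
\item If $|S'\setminus S|=1$, then $D_{S,S'}$ is injective on the homology of every $T_S$-graded piece.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:unique}
Such a differential exists. Any two are related by a grading-preserving automorphism that commutes with $\jmath$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:domains}(c), a filtered linear endomorphism of $\F_S$ cannot raise $\gr$, and it is diagonal if it preserves $\gr$. With \eqref{eq:stab}, this has two consequences for $T_S$-filtered chain maps $\F_S\to\F_{S'}$.
\begin{enumerate}
\item[(i)] Those of positive degree are filtered null-homotopic.
\item[(ii)] Up to filtered homotopy, exactly one has degree zero and is injective on the homology of the graded pieces. It is a split inclusion.
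\end{enumerate}

We construct $D_{S,S'}$ by induction on $k=|S'\setminus S|$. For $k=1$, use (ii). For $k\geq2$, we need a null-homotopy of the chain map
\[
\sum_{S\subsetneq S''\subsetneq S'}D_{S'',S'}D_{S,S''},
\]
which raises $\gr$ by $k-2$. If $k=2$, it is a sum of two maps as in (ii). If $k>2$, we apply (i).

Given two differentials, we construct an isomorphism $\mathrm{id}+\sum_{S\subsetneq S'}\Phi_{S,S'}$ between them by the same induction, with $\Phi_{S,S'}$ being $T_S$-filtered. The obstruction to finding $\Phi_{S,S'}$ is a filtered chain map that raises $\gr$ by $k-1$. It is null-homotopic by (ii) if $k=1$, and by (i) otherwise. In both constructions we make a choice for one of $(S,S')$ and $(-S,-S')$, and conjugate it for the other.
\end{proof}

\subsection{Identification with the monopole complex}
Apply \S3 to the collection consisting of all the $T_S$ and the extra tours required by Proposition \ref{prop:surgery}(b). Choose $\fu_t\in\U_t$ for one tour in each reversed pair, and use the conjugate element for the other. No system contains both. So for large $m$ we can make these choices in such a way that Proposition \ref{prop:surgery} and Lemma \ref{lem:cells} hold for all the systems and inclusions below.

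Let $\mathcal P$ be the poset of triples $(S_1,S',\ba)$ with $S_1\subset S'$ and $\ba\in\{0,\dots,m\}^{T_{S_1}}$. Going up in $\mathcal P$ decreases $S_1$, increases $S'$, and increases the remaining coordinates of $\ba$. To such a triple we assign the manifold underlying $X(S',T_{S_1})$ at $\ba$. The cobordisms are composed of the $2$-handles of \S\ref{sec:construction} and the cobordisms $e$ or their conjugates. Each $e$ is supported in a ball that is disjoint from the knots in use, so \S\ref{sec:diagrams} applies.

Conjugation acts on $\mathcal P$ by reversing all signs. Its only fixed element is $S_1=S'=\emptyset$, where the manifold is $Y$. There we use an equivariant perturbation, as in \S\ref{sec:pin}. Every other chain in $\mathcal P$ lies in a free orbit. We choose regular data inductively for one chain in each orbit, and conjugate data for the other. The resulting diagram is strictly equivariant.

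The part with $S_1=\emptyset$ gives a total complex and an equivariant chain map
\[
\mathcal T_N=\bigoplus_{S\neq\emptyset}\hat C(Y_S,\s_S),\qquad \epsilon\colon\hat C(Y,\s)\to\mathcal T_N,
\]
where the summand $S$ is shifted down by $|S|-1$.

\begin{proposition}\label{prop:compare}
There is an equivariant homotopy equivalence $\mathcal T_N\simeq\C_N$ that preserves gradings modulo $2g-2$.
\end{proposition}

\begin{proof}
Make the diagram strict over the part of $\mathcal P$ with $S'\neq\emptyset$. For $S\neq\emptyset$ and $\ba\in\{0,\dots,m\}^{T_S}$, put
\[
G_S(\ba)=\holim_{S\subset S_1\subset S'}X(S',T_{S_1})(\ba,m,\dots,m),
\]
where the homotopy limit runs over pairs $(S_1,S')$. For $S\subset S_2$, restriction to a subposet gives maps $G_S(\ba)\to G_{S_2}(\ba,m,\dots,m)$. Passing to filtered complexes as in \S\ref{sec:filt}, we obtain a strict equivariant diagram $S\mapsto G_S$ in which all maps out of $G_S$ are $T_S$-filtered.

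By Proposition \ref{prop:surgery}(a), we may replace $T_{S_1}$ by $T_S$ in this homotopy limit. The projection $(S_1,S')\mapsto S'$ is homotopy initial, since the pairs with $S'\subset S''$ have the terminal element $(S,S'')$. The poset of sets $S'\supset S$ has initial element $S$. Hence $G_S\simeq X(S,T_S)$ as filtered complexes. Under these equivalences, the $T_S$-filtered map $G_S\to G_{S_2}$ becomes
\begin{equation}\label{eq:edge}
e\colon X(S,T_S)\to X(S_2,T_S).
\end{equation}
Replacing $T_{S_1}$ by $\emptyset$ instead, we see in the same way that the unfiltered diagram $G$ is equivalent to $S\mapsto\hat C(Y_S,\s_S)$. These equivalences are equivariant. They have equivariant homotopy inverses on the total complexes, because $\jmath$ permutes the indices $S$ freely.

By Proposition \ref{prop:surgery}(b), each $G_S$ has a filtered deformation retraction onto $\F_S$, with the filtration translated by $\bv(\fu)$. Choose one for each pair $\pm S$ and conjugate it for the other member. The homological perturbation lemma transfers the total differential to an equivariant differential on $\bigoplus_S\F_S$. Its component from $S$ to $S'$ is a sum of composites of diagram maps and retraction data at sets containing $S$. All of these are $T_S$-filtered.

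Suppose that $|S_2\setminus S|=1$. Each graded piece of $X(S,T_S)$ has homology of rank at most one, so $U$ acts on it by zero. By \eqref{eq:sum}, the map \eqref{eq:edge} is injective on the homology of these pieces. By Lemma \ref{lem:cells} and \eqref{eq:stab}, the supports of the graded homologies of its source and target are translates of one finite set. So they coincide. The translation of each $A_t$ is therefore the same for all $S$, and we may remove it.

Finally, the complexes $\F_S$ do not depend on $m$. For large $m$, a differential of degree $-1$ modulo $2g-2$ on their sum has degree exactly $-1$. The transferred differential thus satisfies Definition \ref{def:C}, and Proposition \ref{prop:unique} completes the proof.
\end{proof}

We now regard each complex graded modulo $2g-2$ as a periodic complex graded by $h+\Z$. Let $\mathcal K_N$ be the homotopy fiber of $\epsilon$.

\begin{proposition}\label{prop:converge}
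Fix a number $L$. If $m$ is large, then $H_d(\mathcal K_N)=0$ for $h-N<d\le L$.
\end{proposition}

\begin{proof}
Let $\mathcal K_n$ be the corresponding fiber for the first $n$ balls, so that $\mathcal K_0=\hat C(Y,\s)$. We show by induction that $H_d(\mathcal K_n)=0$ for $h-n<d\le L+2(N-n)$. The case $n=0$ holds because $\HM(Y,\s)$ has top degree $h$.

The complex $\mathcal K_n$ is the fiber of the pair of maps out of $\mathcal K_{n-1}$ given by $e$ and its conjugate, at the $n$th ball. The cone of $U$ on $\hat C(Y,\s)$ has homology in a bounded range of degrees. So for large $m$, its periodic translates do not affect the degrees under consideration. In these degrees, \eqref{eq:sum} identifies $\mathcal K_n$ with the fiber of the diagonal inclusion
\[
\mathcal K_{n-1}\to\cone(U)\oplus\cone(U).
\]
The fiber of the first component is $\mathcal K_{n-1}$ shifted down by two. We get exact sequences
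\begin{gather*}
H_{d+1}(\cone(U))\to H_d(\mathcal K_n)\to H_{d+2}(\mathcal K_{n-1}),\\
H_{d+1}(\mathcal K_{n-1})\to H_{d+1}(\cone(U))\to H_{d+2}(\mathcal K_{n-1}).
\end{gather*}
The groups of $\mathcal K_{n-1}$ that appear here vanish by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:compare}, the periodic complex $\mathcal T_N$ is equivariantly equivalent to the sum of the shifts of $\C_N$ by multiples of $2g-2$. Compose $\epsilon$ with the projection to the unshifted summand. This gives an equivariant, grading-preserving chain map
\[
f\colon\hat C(Y,\s)\to\C_N.
\]
Take $L$ above all the degrees of $\C_N$, and then take $m$ large. By Proposition \ref{prop:converge}, the fiber of $f$ has no homology in degrees above $h-N$.

The map $f$ induces a map of Gysin sequences, so its restriction $f^\jmath$ to the invariant subcomplexes commutes with $Q$. Let $E$ be the homology of the fiber of $f^\jmath$. The Gysin sequence of the fibers shows that $Q\colon E_{d+1}\to E_d$ is onto for $d>h-N$. Since $E$ vanishes in high degrees, $E_d=0$ for all $d>h-N$. Hence $f^\jmath$ induces an isomorphism in degrees $d\geq h+2-N$. Undoing our shift of the monopole grading gives the statement.
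\end{proof}

\section{Examples and applications}

\subsection{$L$-spaces}
Suppose that $\HFhat(Y,\s)=\BF_{(h)}$, and take $N=2$. The four complexes $\F_S$ with $|S|=1$ have homology $\BF_{(h)}$. The four with $|S|=2$ have homology $\BF_{(h)}\otimes\Lambda$, and the maps between them are the inclusions of the top class. Thus $\C_2$ is equivalent to the cellular cochain complex of the boundary of a square, plus four generators in degree $h-2$. The involution is antipodal, so
\[
H_*(\C_2^\jmath)=\BF_{(h)}\oplus\BF_{(h-1)}\oplus\BF^2_{(h-2)}.
\]
Up to a shift, $\HSf(Y,\s)$ is $\BF[[V]][Q]/(Q^3)$, whose ranks begin $1,1,1,0$. The two agree in the top two degrees and differ in the third. So a restriction on the degree in Theorem \ref{thm:main} is necessary.

\subsection{The correction terms}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Every step of Lemma \ref{lem:good} is effective. A triangulation of the exterior gives a diagram, the Sarkar--Wang algorithm makes it nice, and the arcs of the new markers can be traced through the handle decomposition. The $\spinc$ structures, relative gradings, and polygons are read off from the diagrams. The absolute grading on $\HFhat(Y,\s)$, and hence $h$, can also be computed combinatorially \cite{LMW}. A differential as in Definition \ref{def:C} is then found by a finite search. By Theorem \ref{thm:main}, we can compute $\HSf(Y,\s)$ and the action of $Q$ in any finite range of degrees.

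By Poincar\'e duality \cite{L1}, $\HSt_d(Y,\s)$ is dual to $\HSf_{-1-d}(-Y,\s)$. So we can compute $\HSt$ as well, and we know a degree below which it vanishes. Below that degree, the exact sequence
\[
\cdots\to\HSb_d\xrightarrow{i_*}\HSt_d\to\HSf_d\to\HSb_{d-1}\to\cdots
\]
determines $\HSb$, which is $4$-periodic. Let $r_d$ be the rank of $i_*$ in degree $d$. Exactness gives
\[
r_d+r_{d-1}=\dim\HSt_d-\dim\HSf_d+\dim\HSb_{d-1}.
\]
Since $r_d=0$ in low degrees, this determines every $r_d$ recursively. The image of $i_*$ consists of three $V$-towers, in distinct residue classes modulo $4$. We continue the recursion until all three have appeared. By definition, their lowest degrees determine $\alpha$, $\beta$, and $\gamma$.
\end{proof}

In particular, the concordance invariants obtained by applying $\alpha$, $\beta$, and $\gamma$ to the branched double cover of a knot can be computed from a knot diagram.

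\end{document}
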